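\documentclass[12pt, leqno]{article}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper,left=2.4cm,right=2.4cm,top=2.7cm,bottom=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}

\title{\large{\textbf{ON THE SHARPNESS OF THE PHASE TRANSITION\\
IN XY FERROMAGNETS WITH LONG-RANGE INTERACTIONS}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Classical XY ferromagnets on $\Z^d$, $d\geq 2$, with translation-invariant
couplings comparable to $|x|^{-d-\alpha}$ are considered. It is proven that, for
$0<\alpha<3/2$, their phase transition is \textit{sharp}: the susceptibility is
finite all the way up to the onset of long-range order. In particular, the planar
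model with couplings $|x|^{-3}$ has no Berezinskii--Kosterlitz--Thouless phase.
The proof uses neither reflection positivity nor a small parameter. It rests on a
quantitative form of Ginibre's inequality, valid on every graph, which bounds the
covariance of two spin products from below by the cube of a spin current.
\end{abstract}

\section{Aim of the Paper and Class of Models}

A ferromagnet has two natural transition points, one at which its susceptibility
diverges and one at which long-range order sets in. The transition is called sharp
if they coincide. Sharpness is known for percolation \cite{Me86}, for the Ising
model \cite{ABF87, DT16}, for Potts models \cite{DRT19} and, by recent work, for
large classes of real-valued spins \cite{PV26, EHL26}. For the XY model it is a
long-standing problem, and there is a good reason why the methods of these papers
do not apply: they are insensitive to the dimension, whereas the nearest-neighbor
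XY model on $\Z^2$ has a whole phase with infinite susceptibility and no order
\cite{FS81}. Couplings decaying like $|x|^{-d-\alpha}$, with $0<\alpha<2$, produce
order at low temperatures in all dimensions $d \geq 2$; see \cite{KP76, FILS78}.
The question is whether a massless phase survives between the ordered and the
disordered one. For $d=2$, such a phase has been predicted in \cite{GDRT21} to
occur only if $\alpha>7/4$. In this note we exclude it for all $\alpha<3/2$ and all
$d\geq2$. This range contains the dipolar decay law $|x|^{-3}$ in the plane, as
well as the planar models with $1<\alpha<3/2$, whose critical behavior is not
expected to be of mean-field type. The case $\alpha\geq 3/2$, and with it the
nearest-neighbor model on $\Z^3$, is not settled here.

Our starting point is the local Ward identity used by Aizenman and Simon in
\cite{AS80}. It says that one unit of spin current flows between the two arguments
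of the two-point function. They estimate this current by a product of two-point
functions, which is effective as long as the susceptibility of a cube of side $r$
grows more slowly than $r$. We prove a second estimate on the current, Lemma
\ref{L:cubic}, which involves the temperature derivative of the two-point function
and raises this threshold to $r^{3/2}$. It is combined with an a-priori bound,
obtained by comparison with a hierarchical model in the manner of Dyson
\cite{Dy69}. The idea of bounding a critical two-point function in this way is
taken from Hutchcroft's work on long-range percolation \cite{Hu22}.

We now introduce the models. For $x\in\Z^d$, let $|x|=\max_i|x_i|$. Let
$J:\Z^d\to[0,\infty)$ be even and summable, with $J(0)=0$. Each site $x$ carries a
spin $S_x=(\cos\theta_x,\sin\theta_x)$, and the Hamiltonian in a finite set
$\Lambda\subset\Z^d$ is
\begin{equation}\label{eq:H}
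H_\Lambda(\theta)=-\sum_{\{x,y\}\subset\Lambda}J(x-y)\cos(\theta_x-\theta_y).
\end{equation}
We write $\langle\cdot\rangle_{\Lambda,\beta}$ for the average with respect to the
probability measure proportional to $e^{-\beta H_\Lambda}\prod_x d\theta_x$, and
$G_{\Lambda,\beta}(x,y)=\langle\cos(\theta_x-\theta_y)\rangle_{\Lambda,\beta}$.
The only external result needed for our main theorem is \textit{Ginibre's
inequality} \cite{Gi70}: in a finite XY model with non-negative pair couplings and
non-negative magnetic fields in the direction $(1,0)$, the expectation of
$\cos(\sum_x a_x\theta_x)$, for integers $a_x$, is non-negative and is a
non-decreasing function of every coupling and every field. Consequently,
$G_{\Lambda,\beta}(x,y)$ increases, as $\Lambda\nearrow\Z^d$, to a limit
$G_\beta(x-y)\geq0$, which is positive definite and non-decreasing in $\beta$.

For an integer $r\geq1$, the susceptibility of a cube $B$ of side $r$ is
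\begin{equation}\label{eq:F}
F_r(\beta)\stackrel{\text{def.}}{=}r^{-d}\sum_{x,y\in B}G_\beta(x-y)
=\sum_x f_r(x)G_\beta(x),\qquad
f_r(x)=\prod_{i=1}^d\Big(1-\frac{|x_i|}{r}\Big)_+ .
\end{equation}
It is non-decreasing in $r$ and in $\beta$. The Cauchy--Schwarz inequality for the
form defined by $G_\beta$, applied to $B$ and $B+w$, and the fact that
$f_{2r}(x)\geq2^{-d}$ for $|x|\leq r$, give
\begin{equation}\label{eq:PD}
\sum_x f_r(x)G_\beta(x-w)\leq F_r(\beta),\qquad
\sum_{x:\,|x-w|\leq r}G_\beta(x)\leq 2^dF_{2r}(\beta),
\end{equation}
for all $w \in \Z^d$. The susceptibility and the long-range order parameter are
\begin{equation}\label{eq:chi}
\chi(\beta)=\sum_xG_\beta(x)=\lim_{r\to\infty}F_r(\beta),\qquad
M(\beta)^2=\limsup_{r\to\infty}r^{-d}F_r(\beta),
\end{equation}
and the two transition points are
\[
\beta_\chi=\sup\{\beta:\chi(\beta)<\infty\},\qquad
\beta_c=\inf\{\beta:M(\beta)>0\}.
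\]
By \eqref{eq:chi}, one always has $\beta_\chi\leq\beta_c$.

\medskip
\noindent The letters $c,c'$ stand for positive constants that need not be the same
at each occurrence. They never depend on a length scale or on $\Lambda$.

\section{Absence of an Intermediate Phase}\label{S:main}

Given $\alpha>0$, we consider two conditions on the couplings: there are constants
$c_0,c_1\in(0,\infty)$ such that, for all $x\neq0$,
\begin{equation}\label{C1}\tag{C1}
J(x)\leq c_1|x|^{-d-\alpha},
\end{equation}
\begin{equation}\label{C2}\tag{C2}
J(x)\geq c_0|x|^{-d-\alpha}.
\end{equation}
No regularity of $J$ is required. For instance, $J$ may be the sum of an arbitrary
ferromagnetic interaction of finite range and an arbitrarily weak power-law tail.

\begin{thm}\label{T:main} (Sharpness of the transition).

\medskip
\noindent Let $0<\alpha<\min\{d,3/2\}$. If $J$ satisfies \eqref{C1} and \eqref{C2},
then $\beta_c<\infty$ and
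\begin{equation}\label{eq:main}
\beta_\chi=\beta_c .
\end{equation}
Thus $\chi(\beta)<\infty$ for all $\beta<\beta_c$, and $M(\beta)>0$ for all
$\beta>\beta_c$.
\end{thm}

\noindent\textit{Proof.} We first use \eqref{C2} to limit the growth of $F_r$ in
the absence of order. We then use \eqref{C1} to show that such limited growth turns
into boundedness as soon as $\beta$ is lowered.

\begin{lem}\label{L:apriori} (A criterion for long-range order; $0<\alpha<d$).

\medskip
\noindent Assume \eqref{C2}. There exists $c_2=c_2(d,\alpha,c_0)<\infty$ with the
following property. If $\beta,\delta>0$ and
$F_r(\beta)\geq c_2\delta^{-1}r^\alpha$ for some $r\geq1$, then
$M(\beta+\delta)>0$.
\end{lem}

\begin{proof}
Set $r_n=2^nr$ and $\kappa_n=\frac12\delta c_0r_n^{-d-\alpha}$, and write
$\Phi_B=\sum_{x\in B}S_x$. Fix $m\geq1$ and a cube of side $r_m$. For
$0\leq n\leq m$, partition this cube into cubes of side $r_n$, called $n$-blocks.
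Choose a set $\Lambda$ containing the cube and so large that
$\langle|\Phi_B|^2\rangle_{\Lambda,\beta}\geq\frac12r^dF_r(\beta)$ for every
$0$-block $B$. (For vectors in spin space, $|\cdot|$ is the Euclidean norm.)

Let $\langle\cdot\rangle_n$ be the model obtained from
$\langle\cdot\rangle_{\Lambda,\beta}$ by adding, for each $j=1,\dots,n$, the amount
$\kappa_j$ to the coupling $\beta J(x-y)$ of every pair of distinct sites $x,y$
lying in a common $j$-block. The total amount added to this pair is at most
\[
\sum_{j:\,r_j>|x-y|}\kappa_j\leq\delta c_0|x-y|^{-d-\alpha}\leq\delta J(x-y).
\]
Let $q_n$ be the minimum of $r_n^{-2d}\langle|\Phi_B|^2\rangle_n$ over all
$n$-blocks $B$. By the hypothesis and by Ginibre's inequality,
\begin{equation}\label{eq:q0}
q_0\geq\tfrac12c_2\delta^{-1}r^{\alpha-d},\qquad
r_m^{-d}F_{r_m}(\beta+\delta)\geq q_m .
\end{equation}
We claim that, for $n<m$ and with an absolute constant $c$,
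\begin{equation}\label{eq:rec}
q_{n+1}\geq q_n\big(1-c\,(\kappa_{n+1}r_n^{2d}q_n)^{-1/4}\big).
\end{equation}

To prove this, abbreviate $v=r_n^{2d}q_n$ and $\kappa=\kappa_{n+1}$. Let $B$ be an
$(n+1)$-block and let $A$ be one of the $2^d$ $n$-blocks contained in it. The
Bessel function $I_0(t)=\frac1{2\pi}\int_0^{2\pi}e^{t\cos\theta}d\theta$ is an
increasing convex function of $t^2$, and $\log I_0(t)\geq t-c\sqrt t$ for all
$t\geq0$. By rotation invariance and Jensen's inequality,
\[
\langle e^{h\Phi^1_A}\rangle_n=\langle I_0(h|\Phi_A|)\rangle_n\geq I_0(h\sqrt v),
\qquad h>0 .
\]
The logarithm of the left-hand side is convex in $h$ and vanishes at $h=0$. Hence
\begin{equation}\label{eq:response}
\frac{d}{dh}\log\langle e^{h\Phi^1_A}\rangle_n\geq\frac{\log I_0(h\sqrt v)}{h}
\geq\sqrt v\,\big(1-c\,(h\sqrt v)^{-1/2}\big)_+ .
\end{equation}
This derivative is the mean of $\Phi^1_A$ when a field $h$ acts on $A$, and it can
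only increase if the field acts on all of $B$. We sum over $A$ and use rotation
invariance. If $\langle\cdot\rangle_{n,b}$ denotes the model
$\langle\cdot\rangle_n$ with a field $b\in\mathbb{R}^2\setminus\{0\}$ acting on
$B$, we get
\begin{equation}\label{eq:infield}
\langle|\Phi_B|^2\rangle_{n,b}\geq|\langle\Phi_B\rangle_{n,b}|^2
\geq 4^dv\,\big(1-2c\,(|b|\sqrt v)^{-1/2}\big).
\end{equation}
Adding $\kappa$ to all couplings inside $B$ multiplies the Boltzmann weight by a
constant times $e^{\kappa|\Phi_B|^2/2}=\int e^{b\cdot\Phi_B}d\gamma(b)$, where
$\gamma$ is the centered Gaussian measure on $\mathbb{R}^2$ with covariance
$\kappa\,\mathrm{Id}$. The resulting model is therefore the mixture of the models
$\langle\cdot\rangle_{n,b}$ with respect to the probability measure $\tilde\gamma$
proportional to $\langle I_0(|b||\Phi_B|)\rangle_n\,d\gamma(b)$. This density
increases with $|b|$, so that
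\[
\int|b|^{-1/2}d\tilde\gamma(b)\leq\int|b|^{-1/2}d\gamma(b)=c'\kappa^{-1/4}.
\]
We integrate \eqref{eq:infield} against $\tilde\gamma$ and then add the couplings
in the other $(n+1)$-blocks, which does not decrease
$\langle|\Phi_B|^2\rangle$. This proves \eqref{eq:rec}.

As long as $q_n\geq q_0/2$, \eqref{eq:q0} gives
$\kappa_{n+1}r_n^{2d}q_n\geq 2^{-d-\alpha-3}c_0c_2\,2^{n(d-\alpha)}$. Since
$\alpha<d$, we may fix $c_2$ so large that the corresponding relative losses in
\eqref{eq:rec}, summed over all $n\geq0$, are at most $1/2$. By induction,
$q_m\geq q_0/2$. As $m$ was arbitrary, \eqref{eq:q0} yields
$M(\beta+\delta)^2\geq\frac14c_2\delta^{-1}r^{\alpha-d}>0$.
\end{proof}

The next lemma is the main new ingredient. It concerns an XY model on an arbitrary
finite set, with arbitrary non-negative pair couplings and no field, whose
two-point function we denote by $G$. For four sites $o,x,z,w$, not necessarily
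distinct, let
\begin{equation}\label{eq:ISP}
\begin{split}
I&=\langle\sin(\theta_o-\theta_x)\sin(\theta_z-\theta_w)\rangle,\\
\Sigma&=\langle\cos(\theta_o-\theta_x)\cos(\theta_z-\theta_w)\rangle
 -G(o,x)G(z,w),\\
P&=G(o,z)G(w,x)+G(o,w)G(z,x).
\end{split}
\end{equation}

\begin{lem}\label{L:cubic} (Two bounds on the spin current).

\medskip
\noindent One has $\Sigma\geq0$, and
\begin{equation}\label{eq:cubic}
|I|\leq\tfrac12P,\qquad\qquad |I|^3\leq\tfrac14\,\Sigma\,P^2 .
\end{equation}
\end{lem}

The positivity of $\Sigma$ is Ginibre's, and a bound of the first kind is used in
\cite{AS80}. We prove the lemma in Section \ref{S:euler} and turn to its
consequences. Call $\varphi:\Z^d\to[0,1]$ a \textit{cutoff} if it has finite
support and $\varphi(0)=1$. For $s\in\{1,\frac32\}$, set
\begin{equation}\label{eq:cap}
V_\beta(\varphi)=\sum_xG_\beta(x)\varphi(x),\qquad
\cC_{s,\beta}(\varphi)=\sum_{z,w\in\Z^d}G_\beta(z)\,J(z-w)\,
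|\varphi(z)-\varphi(w)|^s .
\end{equation}
Both quantities are finite and non-decreasing in $\beta$.

\begin{lem}\label{L:diff} (Effect of lowering $\beta$).

\medskip
\noindent Let $\varphi$ be a cutoff and $\beta>0$.\\
i) If $\beta\,\cC_{1,\beta}(\varphi)\leq1$, then
$\chi(\beta)\leq2V_\beta(\varphi)<\infty$.\\
ii) If $C>0$ and $\cC_{3/2,\beta}(\varphi)\leq C$, then, for all $0<\beta'<\beta$
and $R\geq1$,
\begin{equation}\label{eq:diff}
F_R(\beta')\leq\max\Big\{2V_\beta(\varphi),\;
F_R(\beta)\exp\Big(-\frac{\beta-\beta'}{2\beta^3C^2}\Big)\Big\}.
\end{equation}
\end{lem}

\begin{proof}
Fix $R$, a finite set $\Lambda\ni0$ and $t\in(0,\beta]$. Let $I^x_{zw}$,
$\Sigma^x_{zw}$ and $P^x_{zw}$ be the quantities \eqref{eq:ISP} for the model
$\langle\cdot\rangle_{\Lambda,t}$, with $o=0$. The integral of
$\sum_y\varphi(y)\,\partial_{\theta_y}[\sin(\theta_0-\theta_x)e^{-tH_\Lambda}]$
over all angles vanishes. This is the Ward identity
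\begin{equation}\label{eq:ward}
(1-\varphi(x))\,G_{\Lambda,t}(0,x)
=t\sum_{\{z,w\}\subset\Lambda}J(z-w)\,(\varphi(z)-\varphi(w))\,I^x_{zw}.
\end{equation}
Define
\[
Y_\Lambda(t)=\sum_{x\in\Lambda}f_R(x)G_{\Lambda,t}(0,x),\qquad
X_\Lambda(t)=\sum_{x\in\Lambda}f_R(x)(1-\varphi(x))G_{\Lambda,t}(0,x).
\]
As $\Lambda\nearrow\Z^d$, the first sum increases to $F_R(t)$, and the second to a
limit $X(t)\geq F_R(t)-V_\beta(\varphi)$. With sums running over $x\in\Lambda$ and
$\{z,w\}\subset\Lambda$, we have
\begin{align}
\sum f_R(x)J(z-w)\,\Sigma^x_{zw}&=Y_\Lambda'(t),\label{eq:sumS}\\
\sum f_R(x)J(z-w)\,|\varphi(z)-\varphi(w)|^sP^x_{zw}
&\leq\cC_{s,\beta}(\varphi)\,F_R(t).\label{eq:sumP}
\end{align}
Indeed, \eqref{eq:sumS} follows by differentiation, and \eqref{eq:sumP} holds
because $\sum_xf_R(x)P^x_{zw}\leq(G_t(z)+G_t(w))F_R(t)$, by \eqref{eq:PD}.

We multiply \eqref{eq:ward} by $f_R(x)$ and sum over $x$. For $t=\beta$, the first
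bound in \eqref{eq:cubic} and \eqref{eq:sumP} give
\[
F_R(\beta)-V_\beta(\varphi)\leq X(\beta)
\leq\tfrac12\beta\,\cC_{1,\beta}(\varphi)F_R(\beta).
\]
Under the hypothesis of i), this implies $F_R(\beta)\leq2V_\beta(\varphi)$ for
every $R$, which proves i).

Using the second bound in \eqref{eq:cubic} instead, followed by H\"older's
inequality with exponents $3$ and $3/2$, we obtain
\begin{equation}\label{eq:holder}
X_\Lambda(t)^3\leq\tfrac14\,\beta^3\,Y_\Lambda'(t)\,\big(CF_R(t)\big)^2 .
\end{equation}
To prove ii), we may assume that $F_R(\beta')>2V_\beta(\varphi)$. Then
$X(t)\geq F_R(t)/2$ for all $t\in[\beta',\beta]$. We solve \eqref{eq:holder} for
$Y'_\Lambda$, integrate over $[t_1,t_2]\subset[\beta',\beta]$ and let
$\Lambda\nearrow\Z^d$. By monotone convergence,
\[
F_R(t_2)-F_R(t_1)\geq\int_{t_1}^{t_2}\frac{4X(t)^3}{\beta^3C^2F_R(t)^2}\,dt
\geq\frac{t_2-t_1}{2\beta^3C^2}\,F_R(t_1).
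\]
Applying this along finer and finer partitions of $[\beta',\beta]$ yields
\eqref{eq:diff}.
\end{proof}

We will use a cutoff varying on one scale and a logarithmic one, as is customary in
arguments of Mermin--Wagner type. For integers $r,n\geq1$, let
\[
\psi_r(x)=\min\big\{1,(2-|x|/r)_+\big\},\qquad
\varphi_n=\frac1n\sum_{j=0}^{n-1}\psi_{2^j}.
\]
By \eqref{eq:PD},
\begin{equation}\label{eq:V}
V_\beta(\psi_r)\leq2^dF_{4r}(\beta),\qquad
V_\beta(\varphi_n)\leq2^dF_{2^{n+1}}(\beta).
\end{equation}

\begin{lem}\label{L:cap} (Estimates on the cutoffs).

\medskip
\noindent Assume \eqref{C1}, with $0<\alpha<3/2$, and let
$\alpha'=\frac12\min\{\alpha,1\}$. Then
\begin{gather}
\cC_{3/2,\beta}(\psi_r)\leq c\,r^{-\alpha}F_{4r}(\beta),\qquad
\cC_{1,\beta}(\psi_r)\leq c\,r^{-\alpha'}F_{4r}(\beta),\label{eq:cap1}\\
\cC_{3/2,\beta}(\varphi_n)\leq c\,n^{-3/2}\sum_{j=0}^{n-1}2^{-j\alpha}
F_{2^{j+2}}(\beta).\label{eq:cap2}
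\end{gather}
\end{lem}

\begin{proof}
The difference $|\psi_r(z)-\psi_r(z+y)|$ is at most $\min\{1,|y|/r\}$, and it
vanishes unless $|z|\leq2r$ or $|z+y|\leq2r$. Hence, by \eqref{eq:PD},
\begin{equation}\label{eq:cap3}
\sum_zG_\beta(z)\,|\psi_r(z)-\psi_r(z+y)|^s
\leq2^{d+1}F_{4r}(\beta)\min\{1,|y|/r\}^s .
\end{equation}
Moreover, for $0<a<s$, summation over dyadic shells gives
\begin{equation}\label{eq:cap4}
\sum_{y\neq0}|y|^{-d-a}\min\{1,|y|/r\}^s\log(2+|y|/r)\leq c\,r^{-a}.
\end{equation}
Since \eqref{C1} remains true with $\alpha'$ in place of $\alpha$, the bounds
\eqref{eq:cap1} follow upon taking $(a,s)=(\alpha,\frac32)$ and
$(a,s)=(\alpha',1)$.

For \eqref{eq:cap2}, fix $z,w$ with $\varphi_n(z)\neq\varphi_n(w)$. Put
$u_j=|\psi_{2^j}(z)-\psi_{2^j}(w)|$, and let $k$ be the largest $j<n$ with
$u_j\neq0$. If $j\leq k$ and $u_j\neq0$, then $\min\{|z|,|w|\}<2^{j+1}$ and
$\max\{|z|,|w|\}>2^k$, so that $2^{k-j}\leq2+|z-w|/2^j$. By H\"older's inequality,
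\[
\Big(\sum_{j\leq k}u_j\Big)^{3/2}
\leq\Big(\sum_{i\geq1}i^{-2}\Big)^{1/2}\sum_{j\leq k}(1+k-j)\,u_j^{3/2}
\leq c\sum_{j<n}\log\big(2+|z-w|/2^j\big)\,u_j^{3/2}.
\]
We multiply by $n^{-3/2}G_\beta(z)J(z-w)$, sum over $z$ and $w$, and apply
\eqref{eq:cap3} and \eqref{eq:cap4}, with $r=2^j$, to the $j$-th term.
\end{proof}

We can now finish the proof of Theorem \ref{T:main}. Since $F_1=1$, Lemma
\ref{L:apriori}, with $r=1$ and $\delta=c_2$, shows that $\beta_c<\infty$. Let
$0<\beta_2<\beta_c$, and choose $\beta_2<\beta_1<\beta_0<\beta_c$. From here on,
constants may depend on these three numbers. Lemma \ref{L:apriori}, with
$\delta=(\beta_c-\beta_0)/2$, implies that
\begin{equation}\label{eq:step0}
F_r(\beta_0)\leq c\,r^\alpha,\quad\text{for all } r\geq1 .
\end{equation}
We improve this bound in three steps, in which only \eqref{C1} is used.

First, \eqref{eq:step0}, \eqref{eq:V} and \eqref{eq:cap2} give
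$V_{\beta_0}(\varphi_n)\leq c\,2^{n\alpha}$ and
$\cC_{3/2,\beta_0}(\varphi_n)\leq c\,n^{-1/2}$. By Lemma \ref{L:diff}, ii), with
$R=4^n$,
\[
F_{4^n}(\beta_1)\leq c\max\{2^{n\alpha},\,4^{n\alpha}e^{-c'n}\},
\quad\text{for all } n\geq1 .
\]
As $F_r$ is monotone in $r$, there exists $a\in(0,\alpha)$ such that
\begin{equation}\label{eq:step1}
F_r(\beta_1)\leq c\,r^{a},\quad\text{for all } r\geq1 .
\end{equation}

Second, \eqref{eq:step1}, \eqref{eq:V} and \eqref{eq:cap1} give
$V_{\beta_1}(\psi_r)\leq c\,r^a$ and
$\cC_{3/2,\beta_1}(\psi_r)\leq c\,r^{a-\alpha}$. We apply Lemma \ref{L:diff}, ii)
again, with the cutoff $\psi_r$ and $r=\lceil R^{\alpha'/(2a)}\rceil$, and find that
\begin{equation}\label{eq:step2}
F_R(\beta_2)\leq c\max\big\{r^a,\,R^a\exp(-c'r^{2(\alpha-a)})\big\}
\leq c\,R^{\alpha'/2},\quad\text{for all } R\geq1 .
\end{equation}

Third, \eqref{eq:step2} and \eqref{eq:cap1} give
$\cC_{1,\beta_2}(\psi_r)\leq c\,r^{-\alpha'/2}$. For large $r$, Lemma
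\ref{L:diff}, i) applies and shows that $\chi(\beta_2)<\infty$. Since
$\beta_2<\beta_c$ was arbitrary, \eqref{eq:main} follows, subject to Lemma
\ref{L:cubic}. \hfill$\square$

\medskip
Because \eqref{C2} served only to obtain \eqref{eq:step0}, the argument also
restricts the massless phases of models with faster decaying couplings.

\begin{corollary}\label{C:growth} (Growth of the susceptibility in a massless
phase).

\medskip
\noindent Suppose that $J(x)\leq c\,|x|^{-d-3/2}$ for $x\neq0$; (for example, $J$
has finite range). Then, for every $\beta>\beta_\chi$,
\begin{equation}\label{eq:growth}
\limsup_{r\to\infty}\frac{\log F_r(\beta)}{\log r}\geq\frac32 .
\end{equation}
\end{corollary}

\begin{proof}
Otherwise, \eqref{eq:step0} holds with $\beta_0=\beta$ and some
$\alpha\in(0,3/2)$, for which \eqref{C1} is satisfied. The three steps above then
show that $\chi$ is finite on $(0,\beta)$, contrary to $\beta>\beta_\chi$.
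\end{proof}

\section{Expansion in Eulerian Orientations}\label{S:euler}

It remains to prove Lemma \ref{L:cubic}. We expand two independent copies of the
model in multigraphs and count orientations. The identity \eqref{eq:double} below
is the combinatorial form of Ginibre's passage to sums and differences of angles
\cite{Gi70}. Multigraph and loop expansions of the XY model, with a switching
lemma, were developed by van Engelenburg and Lis \cite{EL23}.

\medskip
\noindent\textit{Proof of Lemma \ref{L:cubic}.} Let $\Lambda$ be the set of sites.
By a multigraph $\Gamma$ on $\Lambda$ we mean a finite set of labelled edges, each
joining two distinct sites. For $a\in\Z^\Lambda$, let $N_\Gamma(a)$ be the number
of orientations of $\Gamma$ for which, at every site $y$, the out-degree minus the
in-degree equals $a_y$. Reversing all edges shows that $N_\Gamma(a)=N_\Gamma(-a)$.
Furthermore,
\begin{equation}\label{eq:switch}
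\sum_{A\subset\Gamma}N_A(a)\,N_{\Gamma\setminus A}(b)
=N_\Gamma(a+b)\,N_\Gamma(a-b),
\end{equation}
where the sum is over all subsets of edges. Indeed, a subset $A$, together with
orientations of $A$ and of $\Gamma\setminus A$, determines two orientations of
$\Gamma$: the given one, and the one with all edges outside $A$ reversed. This map
is a bijection onto the pairs counted on the right-hand side, since $A$ is
recovered as the set of edges on which the two orientations agree.

With $\delta_y$ denoting the indicator function of $y$, we put
\[
a_1=\delta_o-\delta_x+\delta_z-\delta_w,\qquad
a_2=\delta_o-\delta_x-\delta_z+\delta_w,\qquad
a_3=\delta_o+\delta_x-\delta_z-\delta_w,
\]
and $N_i=N_i(\Gamma)=N_\Gamma(a_i)$.

\begin{lem}\label{L:triangle} (Two triangle inequalities).

\medskip
\noindent For every multigraph $\Gamma$,
\begin{equation}\label{eq:triangle}
|N_1-N_2|\leq N_3,\qquad\qquad|N_1^2-N_2^2|\leq N_3^2 .
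\end{equation}
\end{lem}

The first inequality and its proof by decomposition into trails are familiar from
the six-vertex model; see Cai, Liu and Lu \cite{CLL19}. Inequalities between
squares, related to the second one, occur in the study of perfect matchings
\cite{CL20}.

\begin{proof}
Attach one external half-edge to each of $o,x,z,w$; (a site that occurs several
times in this list receives several of them). Then $N_i$ counts the orientations in
which in-degree and out-degree agree at every site, given that an external
half-edge points inward if the corresponding term of $a_i$ has a plus sign, and
outward otherwise. If some site has odd degree, all $N_i$ vanish. We may thus
assume that each site $y$ carries an even number, $2k_y$, of half-edges.

A \textit{wiring} is a partition, at every site, of its half-edges into pairs. It
decomposes the graph into closed trails and two open trails, and the latter pair up
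the four external half-edges. Call an orientation compatible with a wiring if each
pair consists of one incoming and one outgoing half-edge. Each orientation counted
by $N_i$ is compatible with exactly $D=\prod_yk_y!$ wirings. Conversely, a wiring
with $\ell$ closed trails is compatible with $2^\ell$ of these orientations if each
open trail joins an inward to an outward external half-edge, and with none
otherwise. Let $W_{ox}$, $W_{oz}$ and $W_{ow}$ be the sums of $2^\ell/D$ over the
wirings that join the first external half-edge to the second, third and fourth one,
respectively. Double counting gives
\[
N_1=W_{ox}+W_{ow},\qquad N_2=W_{ox}+W_{oz},\qquad N_3=W_{oz}+W_{ow},
\]
whence the first inequality.

Next, \eqref{eq:switch}, with $a=a_i$ and $b=0$, reads
\[
N_i(\Gamma)^2=\sum_{A\subset\Gamma}N_i(A)\,N_{\Gamma\setminus A}(0).
\]
The weights $N_{\Gamma\setminus A}(0)$ are non-negative and do not depend on $i$.
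The second inequality therefore follows from the first one, applied to every $A$.
\end{proof}

We return to the spin system. Its Boltzmann weight is the product, over pairs
$e=\{y,y'\}\subset\Lambda$, of the factors
$\exp[K_e\cos(\theta_y-\theta_{y'})]$, with $K_e\geq0$. Let $Z(a)$ be the integral
of $e^{ia\cdot\theta}$ times this weight with respect to
$\prod_yd\theta_y/2\pi$, so that $\langle\cos(a\cdot\theta)\rangle=Z(a)/Z(0)$. For
a family $n=(n_e)$ of non-negative integers, let $\Gamma_n$ be the multigraph with
$n_e$ edges joining the two sites of $e$, and let
$\rho(n)=\prod_e(K_e/2)^{n_e}/n_e!$. Expanding the exponentials and writing each
cosine as a sum of two phases, one obtains the convergent series
\[
Z(a)=\sum_n\rho(n)N_{\Gamma_n}(a).
\]
Since $\rho(m)\rho(n-m)=\rho(n)\prod_e\binom{n_e}{m_e}$, \eqref{eq:switch} implies
that
\begin{equation}\label{eq:double}
\langle\cos(a\cdot\theta)\rangle\,\langle\cos(b\cdot\theta)\rangle
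=\big[N_\Gamma(a+b)\,N_\Gamma(a-b)\big],\qquad
[g]\stackrel{\text{def.}}{=}Z(0)^{-2}\sum_n\rho(n)\,g(\Gamma_n).
\end{equation}
Note that $[\,\cdot\,]$ is integration against a positive measure. Particular cases
of \eqref{eq:double} are
\begin{align*}
[N_i^2]&=\langle\cos(a_i\cdot\theta)\rangle,& [N_1N_2]&=G(o,x)G(z,w),\\
[N_1N_3]&=G(o,w)G(z,x),& [N_2N_3]&=G(o,z)G(w,x).
\end{align*}
By the addition formula for the cosine, the quantities \eqref{eq:ISP} are thus
given by
\begin{equation}\label{eq:ISP2}
2I=[N_2^2-N_1^2],\qquad 2\Sigma=[(N_1-N_2)^2],\qquad P=[N_3(N_1+N_2)].
\end{equation}
In particular, $\Sigma\geq0$. The first inequality in \eqref{eq:triangle} gives
$|N_1^2-N_2^2|\leq N_3(N_1+N_2)$, and hence $2|I|\leq P$. The second one gives
\[
|N_1^2-N_2^2|^3=(N_1-N_2)^2(N_1+N_2)^2\,|N_1^2-N_2^2|
\leq(N_1-N_2)^2\,\big(N_3(N_1+N_2)\big)^2 .
\]
We take cube roots and apply H\"older's inequality to $[\,\cdot\,]$. In view of
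\eqref{eq:ISP2}, the result is $2|I|\leq(2\Sigma)^{1/3}P^{2/3}$, which is the
second bound in \eqref{eq:cubic}. This proves Lemma \ref{L:cubic}, and with it
Theorem \ref{T:main}. \hfill$\square$

\section{Epilogue}\label{S:epilogue}

We end with two consequences of Theorem \ref{T:main} and a comment on its
limitations.

First, under the assumptions of the theorem, $\beta_c$ is also the point at which a
spontaneous magnetization appears. Let $\mu(\beta,h)$ be the mean of $\cos\theta_0$
in the thermodynamic limit, when the Boltzmann weight is multiplied by
$\exp(h\sum_x\cos\theta_x)$, $h>0$. The argument leading to \eqref{eq:response},
applied to a cube of side $r$ with $v=r^dF_r(\beta)$, gives
\[
\mu(\beta,h)\geq r^{-d}\sqrt v\,\big(1-c\,(h\sqrt v)^{-1/2}\big).
\]
Letting $r\to\infty$, we get $\mu(\beta,h)\geq M(\beta)$ for all $h>0$, and
$M(\beta)$ is positive for $\beta>\beta_c$. In the other direction, the partition
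function of the XY ferromagnet has only imaginary zeros in $h$ \cite{DN75}. Its
Hadamard factorization then shows, as in \cite{Ne75}, that
$\mu(\beta,h)\leq\frac12h\chi(\beta)$. By Theorem \ref{T:main}, this tends to zero
with $h$ for every $\beta<\beta_c$.

Second, let $J_0$ be a ferromagnetic interaction of finite range, and let
$J(x)=J_0(x)+\varepsilon|x|^{-d-\alpha}$ for $x \neq 0$, with $\varepsilon>0$ and
$\alpha$ as in Theorem \ref{T:main}. By that theorem and Ginibre's inequality,
$\beta_c(J)=\beta_\chi(J)\leq\beta_\chi(J_0)$. Thus a tail of this kind, however
weak, produces long-range order at every $\beta>\beta_\chi(J_0)$.

Finally, the number $3/2$ is the H\"older exponent conjugate to the power $3$ in
\eqref{eq:cubic}. The constants in \eqref{eq:cubic} are optimal, as one sees by
taking all couplings to be zero and $o=z\neq x=w$. We do not claim that the range
of $\alpha$ in Theorem \ref{T:main} is optimal. If
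$G_\beta(x)=|x|^{2-d-\eta+o(1)}$, Corollary \ref{C:growth} says that
$\eta\leq1/2$ for $\beta>\beta_\chi$. In two dimensions, the value $\eta=1/4$
associated with the Berezinskii--Kosterlitz--Thouless point suggests that the true
threshold is $7/4$, in agreement with \cite{GDRT21}. For the nearest-neighbor model
on $\Z^3$, our argument rules out an intermediate phase with $\eta>1/2$, but not
one with $0\leq\eta\leq1/2$.

\end{document}
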